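\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimhyp}{\dim_{\operatorname{hyp}}}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\interior}{int}

\title[Conformal measures and hyperbolic dimension]{Conformal measures and hyperbolic dimension\\ of transcendental functions}
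\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a transcendental meromorphic function (more generally, a transcendental Ahlfors islands map) has a locally finite conformal measure of exponent $t$ if and only if $t$ is at least its hyperbolic dimension. For meromorphic functions with finitely many singular values, the measure can be chosen finite, and the hyperbolic dimension also equals the dynamical dimension. We construct entire functions for which these two further statements fail.
\end{abstract}
\maketitle

\section{Introduction}

For a rational function $f$ of degree at least two, work of Denker and Urba\'nski \cite{DU} and of Przytycki \cite{P} shows that the following four numbers are equal.
\begin{enumerate}
\item The Hausdorff dimension of the \emph{radial Julia set} $J_r(f)$.
\item The \emph{hyperbolic dimension} $\dimhyp(f)$.
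\item The \emph{dynamical dimension}, i.e.\ the supremum of $\dim_H\mu$ over the ergodic invariant probability measures $\mu$ of positive entropy.
\item The least exponent of a \emph{conformal probability measure}.
\end{enumerate}
Rempe \cite{R} asked how much of this theory survives for arbitrary transcendental meromorphic functions, and proved that (1) and (2) always agree. Here we determine what happens to (3) and (4).

Conformal measures have been constructed for many special classes of transcendental functions; see the survey \cite{MU}. The most general results we know are due to Bara\'nski, Karpi\'nska and Zdunik. They consider functions with finitely many singular values, as well as non-exceptional functions with a bounded singular set whose postsingular set is not dense in the Julia set. For these they prove Bowen's formula \cite{BKZ1}. In \cite{BKZ2} they obtain a conformal measure under two further assumptions: that there is a logarithmic tract over $\infty$, and that the pressure has a zero. The existence of a conformal measure of exponent $\dim_HJ_r(f)$ in general is recorded there as an open question.

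We regard $\infty$ as a point of $J(f)$, and write $E$ for the set of the at most two points with finite backward orbit. Measures on $E$ must be disregarded; for instance, the Dirac mass at $0$ is conformal for $ze^z$ with every exponent. By a \emph{conformal measure} we therefore mean a nonzero, locally finite measure on $J(f)\setminus E$ that satisfies Sullivan's transformation rule (Definition \ref{defn:conformal}). It may have an atom at $\infty$ if $\infty\notin E$.

\begin{thm}[Exponents of conformal measures]\label{thm:main}
Let $f:\C\to\Ch$ be any transcendental meromorphic function, and let $t>0$. Then $f$ has a $t$-conformal measure if and only if $t\geq\dimhyp(f)$. Moreover,
\[ \dimhyp(f)=\dim_HJ_r(f)=\min\{t>0: f\text{ has a $t$-conformal measure}\}. \]
\end{thm}

\begin{remark}
We prove this for all transcendental Ahlfors islands maps. The equality of (1) and (2) is not used, but obtained again. A version of Bowen's formula with no assumption on the singular values follows (Corollary \ref{cor:bowen}).
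\end{remark}

\begin{thm}[Conformal probability measures]\label{thm:finite}
Suppose that a transcendental meromorphic function $f$ has a logarithmic tract over each point of $E\cap J(f)$. Then $f$ has a $t$-conformal probability measure for every $t\geq\dimhyp(f)$.
\end{thm}

The hypothesis is void if $f$ has no exceptional values. It also holds whenever the singular set is finite, and in that case the whole rational theorem carries over.

\begin{thm}[Finitely many singular values]\label{thm:speiser}
For a transcendental meromorphic function with finitely many singular values, the numbers \textup{(1)--(4)} are equal.
\end{thm}

No integrability condition is imposed on the measures in (3). For general functions, neither (3) nor (4) need equal the hyperbolic dimension. In particular, local finiteness cannot be replaced by finiteness in Theorem \ref{thm:main}.

\begin{thm}[Counterexamples]\label{thm:examples}
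For every $t\in(1,2)$ there are transcendental entire functions $f_1$ and $f_2$, of hyperbolic dimension at most $t$, such that
\begin{enumerate}
\item[(a)] $f_1$ has an ergodic invariant probability measure on $J(f_1)\cap\C$ of positive entropy and Hausdorff dimension $2$;
\item[(b)] $f_2$ has no conformal probability measure, of any exponent, on $J(f_2)\cap\C$.
\end{enumerate}
\end{thm}

Thus Sullivan's existence theorem \cite{S} fails for entire functions. We do not decide whether (a) can occur with a bounded singular set.

Theorem \ref{thm:main} is proved by placing masses on a backward orbit, as Patterson and Sullivan did, and letting the base point tend to the essential singularity. This device comes from Martin boundary theory. Thomsen \cite{T} used it to construct conformal measures for local homeomorphisms of non-compact spaces with non-positive pressure. We do not know in advance that any pressure is finite. Our main observation is that it suffices to count the orbits that stay in a compact subset of the domain. These meet only finitely many singularities, so they can be estimated at ``safe'' base points as in \cite{P,PRS}, and the estimates need not be uniform in the compact set.

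The proof of Theorem \ref{thm:speiser} uses the idea, familiar from interval maps \cite{Bu}, that a measure of positive entropy cannot shadow finitely many singular orbits. (For inverse branches of transcendental maps along orbits typical for harmonic measure, see \cite{J}.) The counterexamples use high powers of lemniscate polynomials, as in \cite{LY}, and (a) rests on cutting and stacking, as in \cite{AOW}.

\subsection*{Structure of the article}
Section \ref{sec:defns} contains definitions and a distortion lemma. Theorems \ref{thm:main}, \ref{thm:speiser} and \ref{thm:examples} are proved in Sections \ref{sec:conformal}, \ref{sec:entropy} and \ref{sec:examples}. The appendix deals with logarithmic tracts and proves Theorem \ref{thm:finite}.

\subsection*{Notation}
We let $X$ be a compact Riemann surface with a conformal metric of constant curvature, and $W\subsetneq X$ a nonempty open set. Meromorphic functions, including entire ones, correspond to $W=\C$ and $X=\Ch$. Distances, discs $\D_r(z)$ and derivatives $\|Df\|$ refer to the metric of $X$, while $B(a,r)$ and $|f'|$ are Euclidean. A \emph{branch} is a holomorphic branch of the inverse of some iterate. The dimension $\dim_H\mu$ of a measure is the infimum of the dimensions of its sets of full measure.

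\section{Definitions}\label{sec:defns}

\subsection*{Ahlfors islands maps}
An \emph{island} of a map over a Jordan domain is a domain that is mapped conformally onto it. Following Epstein, a nonconstant holomorphic map $f:W\to X$ is an \emph{Ahlfors islands map} if, for some $k$, the following holds. Given $k$ Jordan domains with disjoint closures, and a domain $U$ that meets $\partial W$, each component of $U\cap W$ contains an island of $f$ over one of them. Transcendental meromorphic functions have this property by the five islands theorem.

Until the end of Section \ref{sec:entropy}, $f$ is such a map; recall that $W\neq X$. The Fatou set consists of the points that are eventually mapped outside $\cl W$, and those near which all iterates are defined and normal. Its complement $J=J(f)$ is completely invariant and contains $\partial W$. We use the following facts \cite[Theorem 2.4 and Lemma 2.5]{R}.

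\begin{thm}[Baker, Epstein]\label{thm:islands}
The set $J$ is perfect, and repelling periodic points are dense in it. There is a number $k$ such that, among any $k$ Jordan domains with disjoint closures, there is one over which every open set meeting $J$ contains an island of some iterate.
\end{thm}

Let $E$ be the set of points with finite backward orbit. Note that $f^{-1}(E)\subset E$.

\begin{lem}[Exceptional points]\label{lem:exceptional}
The set $E$ is finite. Every point of $X\setminus E$ has an iterated preimage in every open set $U$ that meets $J$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:islands}, among any $k$ points there is one with iterated preimages in all open sets meeting $J$. So $\#E<k$. Likewise, fewer than $k$ points have no iterated preimage in $U$. These form a backward invariant set, and hence belong to $E$.
\end{proof}

\subsection*{Conformal measures}
\begin{defn}[Conformal measures]\label{defn:conformal}
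Let $t>0$. A \emph{$t$-conformal measure} is a nonzero Borel measure $m$ on $X\setminus E$, carried by $J$ and finite on compact subsets of $X\setminus E$, such that
\begin{equation}\label{eq:conformal}
 m(f(A))=\int_A\|Df\|^t\,dm
\end{equation}
for all Borel sets $A\subset W\setminus E$ on which $f$ is injective. We speak of a \emph{$t$-conformal probability measure} if $m$ has mass one and, with $m(E):=0$, satisfies \eqref{eq:conformal} for all Borel sets $A\subset W$ on which $f$ is injective.
\end{defn}

\subsection*{Radial Julia sets and hyperbolic dimension}
A point $x\in J$ belongs to $J_r(f)$ if its orbit is infinitely often able to reach a fixed scale univalently. That is, all $f^n(x)$ are defined, and there is $\delta>0$ such that, for infinitely many $n$, a branch of $f^{-n}$ on $\D_\delta(f^n(x))$ takes $f^n(x)$ to $x$. A compact forward invariant set in $W$ is \emph{hyperbolic} if $\|Df^n\|>1$ on it for some $n$, and $\dimhyp(f)$ is the supremum of the dimensions of such sets. Hyperbolic sets lie in $J_r(f)$ \cite[Lemma 2.9]{R}, so $\dimhyp(f)\leq\dim_HJ_r(f)$.

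\begin{lem}[Distortion]\label{lem:koebe}
There are $C\geq1$, $\rho_*>0$ and an increasing function $\theta$ with $\theta(\rho)\to0$ as $\rho\to0$, such that the following holds. Let $z\in J$ and $\rho\leq\rho_*$, let $g$ be a branch on $\D_\rho(z)$, and set $a:=\rho\|Dg(z)\|$. Then $a\leq\theta(\rho)$, and
\begin{enumerate}
\item[(a)] $C^{-1}\leq\|Dg\|/\|Dg(z)\|\leq C$ on $\D_{\rho/2}(z)$, and $g(\D_{\rho/2}(z))\supset\D_{a/C}(g(z))$;
\item[(b)] $\diam g(\D_{\kappa\rho}(z))\leq Ca/(1-\kappa)^2$ for $0<\kappa<1$.
\end{enumerate}
\end{lem}
\begin{proof}
Given a small $\eps>0$, take a finite $\eps$-dense set of repelling periodic points in $J$. At these points $p$, the numbers $\|Df^n(p)\|$, $n\geq0$, are bounded away from zero. By Cauchy's estimate, if $\rho$ is small enough, no iterate maps $\D_\eps(p)$ into a disc of radius $\rho$. Hence the image of $g$ omits a point within $2\eps$ of each point of $J$, and in particular of $g(z)$.

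If $X=\Ch$, the image also omits a point at a definite distance from $g(z)$, which we rotate to $\infty$. Otherwise we lift $g$ to the universal cover $\C$ or $\D$, with $g(z)$ lifting to $0$. In either case Koebe's one-quarter theorem gives $a=O(\eps)$, and Koebe's theorems give (a) and (b).
\end{proof}

\subsection*{Iterated function systems}
By Theorem \ref{thm:islands} we can fix a disc $D=\D_{\rho_0}(z_0)$, with $z_0\in J$, $\rho_0\leq\rho_*$ and $\cl D\cap E=\emptyset$, over which every open set meeting $J$ contains an island. Set
\[ V:=\D_{\rho_0/2}(z_0),\qquad V':=\D_{\rho_0/4}(z_0),\qquad \lambda(g):=\inf_V\|Dg\|. \]
A \emph{system} is a finite set $\G$ of branches of one iterate $f^{-n}$, $n\geq1$, each defined on $D$ and satisfying $\cl{g(D)}\subset V$. Its elements have disjoint images. Each has an attracting fixed point in $V$, so $\lambda(g)<1$. The limit set of $\G$ is contained in $J$.

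There is a system $\G_0$ with two elements. Indeed, take two islands over $D$ with disjoint closures in $V$, and replace the corresponding branches by suitable iterates of themselves. Hence
\[ h:=\sup\Bigl\{t:\sum_{g\in\G}\lambda(g)^t\geq1\text{ for some system }\G\Bigr\} \]
is positive. By continuity in $t$,
\begin{equation}\label{eq:system}
 \sum_{g\in\G}\lambda(g)^t\leq1\qquad\text{for every system $\G$ and every $t\geq h$.}
\end{equation}

\begin{lem}[Limit sets]\label{lem:limitsets}
The number $h$ is at most the hyperbolic dimension, and at most the dynamical dimension.
\end{lem}
\begin{proof}
Let $\G$ be a system of branches of $f^{-n}$ with $\sum\lambda(g)^t\geq1$, where $t>0$. Increasing $t$, we may assume equality. Let $\nu$ be the Bernoulli measure with weights $\lambda(g)^t$ on the limit set $L$. If $g$ is a composition of elements of $\G$, then $\nu(g(L))\leq\lambda(g)^t$, and $g(L)$ has distance at least $c\lambda(g)$ from the rest of $L$. It follows that $\nu(\D_r(x))\leq Cr^t$ for all $x$ and $r$. So $\bigcup_{j<n}f^j(L)$ is a hyperbolic set that carries the ergodic measure $\frac1n\sum_{j<n}f^j_*\nu$, of positive entropy and dimension at least $t$.
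\end{proof}

\section{Conformal measures and hyperbolic dimension}\label{sec:conformal}

\subsection*{Counting backward orbits}
Call a Borel set $K\subset W$ \emph{admissible} if there are a finite set $S_K\subset X$ and $\eps_K>0$ with the following property. If $w\in K$, and $U\ni f(w)$ is a simply connected domain of diameter less than $\eps_K$ that avoids $S_K$, then a branch of $f^{-1}$ on $U$ takes $f(w)$ to $w$. Finite unions of admissible sets are admissible. So are compact subsets of $W$, since $f$ is locally a proper map with at most one critical value.

Fix admissible sets $K_1\subset K_2\subset\cdots$ such that each compact subset of $W$ lies in one of them. Call $z$ \emph{safe} if
\[ \inf_j\, e^{\eta j}\dist(z,f^j(v))>0\qquad\text{for all $\eta>0$ and all }v\in E\cup\bigcup_nS_{K_n}, \]
where $j\geq0$ ranges over the times for which $f^j(v)$ is defined. An unsafe point either lies on one of countably many orbits, or lies in infinitely many of the discs $\D_{e^{-\eta j}}(f^j(v))$ for some $v$ and some rational $\eta>0$. So the unsafe points form a set of Hausdorff dimension zero.

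Call $z$ \emph{expanding} if $z\in\psi(L_0)$, where $L_0$ is the limit set of $\G_0$ and $\psi$ is a branch on $D$. As $\dim_HL_0>0$, safe expanding points are dense in $J$.

If $z$ is expanding, there is $c>0$ such that for every small $r$ some branch $\phi$ on $D$ satisfies
\begin{equation}\label{eq:expanding}
 \phi(D)\subset\D_r(z)\qquad\text{and}\qquad\lambda(\phi)\geq cr.
\end{equation}
Indeed, $z\in\phi_j(V)$ for all $j$, where $\phi_j=\psi\circ g_1\circ\dots\circ g_j$ and $g_i\in\G_0$. The numbers $\lambda(\phi_j)$ tend to zero, the ratios $\lambda(\phi_{j+1})/\lambda(\phi_j)$ are bounded away from zero, and $\phi_{j+1}(D)\subset\phi_j(V)\subset\D_{C\lambda(\phi_j)}(z)$.

For $K\subset W$, define $\Gamma_0(z,K):=\{z\}$ and $\Gamma_{k+1}(z,K):=K\cap f^{-1}(\Gamma_k(z,K))$.

\begin{lem}[Subexponential growth]\label{lem:growth}
Let $z$ be safe and expanding, let $K$ be one of the sets $K_n$, and let $t\geq h$. Then no point of $\Gamma_k(z,K)$ is critical for $f^k$, and
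\[ \limsup_{k\to\infty}\frac1k\log\sum_{w\in\Gamma_k(z,K)\cap V'}\|Df^k(w)\|^{-t}\leq0. \]
\end{lem}
\begin{proof}
Fix $\eta\in(0,\log2)$, and set $\eps:=\min(\eps_K,\rho_0/8)$ and $r_k:=re^{-\eta k}$. We choose $r$ so small that the following two statements hold for all $k\geq0$. First, every branch on $\D_{r_k}(z)$ maps $\D_{r_{k+1}}(z)$ to a set of diameter less than $\eps$; this is possible by Lemma \ref{lem:koebe}. Second, $f^k(v)\notin\D_{r_k}(z)$ for $v\in S_K$; this is possible because $z$ is safe.

We claim that for each $w\in\Gamma_k(z,K)$ there is a branch $g_w$ of $f^{-k}$ on $\D_{r_k}(z)$ with $g_w(z)=w$. Suppose this holds for $k$, and let $w\in\Gamma_{k+1}(z,K)$. The simply connected domain $g_{f(w)}(\D_{r_{k+1}}(z))$ has diameter less than $\eps_K$ and avoids $S_K$. By admissibility we can pull it back once more, which proves the claim.

Now let $\phi$ be as in \eqref{eq:expanding} for the radius $r_k/2$. The maps $g_w\circ\phi$, for $w\in\Gamma_k(z,K)\cap V'$, are distinct branches of one iterate, and send $D$ into $\D_\eps(w)\Subset V$. So any finitely many of them form a system. By Lemma \ref{lem:koebe},
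\[ \lambda(g_w\circ\phi)\geq c'r_k\|Df^k(w)\|^{-1}, \]
with $c'$ independent of $k$ and $w$. By \eqref{eq:system}, the sum in the statement is at most $(c'r)^{-t}e^{\eta tk}$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection*{Construction of the measures}
For a function $\varphi$ on $W$, write $f_*\varphi(y):=\sum_{f(w)=y}\varphi(w)$, counting preimages with multiplicity. If $\varphi$ is continuous with compact support, then so is $f_*\varphi$.

\begin{thm}[Existence]\label{thm:existence}
For every $t\geq h$ there is a $t$-conformal measure.
\end{thm}
\begin{proof}
Choose safe expanding points $z_n$ that converge to a point of $\partial W$. Each $z_n$ has an iterated preimage in $V'$ by Lemma \ref{lem:exceptional}. After passing to a subsequence of the sets $K_n$, we may assume that this preimage belongs to $\Gamma_k(z_n,K_n)$ for some $k$. Define
\[ \nu_n:=\sum_{k\geq0}e^{-k/n}\sum_{w\in\Gamma_k(z_n,K_n)}\|Df^k(w)\|^{-t}\,\delta_w. \]
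This measure is carried by $J\setminus E$, because $z_n\in J$ is safe. By Lemma \ref{lem:growth}, $0<\nu_n(V')<\infty$. Set $m_n:=\nu_n/\nu_n(V')$.

Let $\varphi\geq0$ be a Borel function that vanishes outside $K_n$. Shifting the index $k$ and using the chain rule, we find
\begin{equation}\label{eq:approx}
 \int f_*\varphi\,dm_n\leq e^{1/n}\int\varphi\,\|Df\|^t\,dm_n,\qquad\text{with equality if }\varphi(z_n)=0.
\end{equation}
In particular,
\begin{equation}\label{eq:forward}
 m_n(f(A))\leq3\int_A\|Df\|^t\,dm_n\qquad\text{for Borel sets }A\subset K_n.
\end{equation}

Let $y\in X\setminus E$. By Lemma \ref{lem:exceptional} there are $j\geq 0$ and a closed disc $A\subset V'$, on which $f^j$ is defined, such that $f^j(A)$ is a neighbourhood of $y$. For large $n$, the compact sets $A,\dots,f^{j-1}(A)$ lie in $K_n$. So \eqref{eq:forward} bounds $m_n(f^j(A))$ independently of $n$. Hence a subsequence of $(m_n)$ converges vaguely on $X\setminus E$ to a locally finite measure $m$. This measure is carried by $J$, and $m(\cl{V'})\geq1$.

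Let $\varphi\geq0$ be continuous with compact support in $W\setminus E$. Then $f_*\varphi$ has compact support in $X\setminus E$. For large $n$, the function $\varphi$ vanishes outside $K_n$ and at $z_n$. So \eqref{eq:approx} yields
\begin{equation}\label{eq:limit}
 \int f_*\varphi\,dm=\int\varphi\,\|Df\|^t\,dm.
\end{equation}
Both sides define Radon measures on $W\setminus E$, so \eqref{eq:limit} holds for all Borel functions $\varphi\geq0$ there. Taking the indicator function of a critical point $c\notin E$ gives $m(\{f(c)\})=0$. There are only countably many critical points, so multiplicities may be ignored, and \eqref{eq:limit} implies \eqref{eq:conformal}.
\end{proof}

The converse direction is the classical argument.

\begin{lem}[Exponents bound the radial dimension]\label{lem:converse}
A $t$-conformal measure $m$ is positive on all open sets meeting $J$, and its existence implies $\dim_HJ_r(f)\leq t$.
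\end{lem}
\begin{proof}
By \eqref{eq:conformal}, $f$ maps null subsets of $W\setminus E$ to null sets. If $U$ is open and meets $J$, the forward images of $U\setminus E$ cover $X\setminus E$. So $m(U\setminus E)>0$. By compactness, $\inf_{y\in J}m(\D_\delta(y)\setminus E)>0$ for each $\delta>0$.

Let $x\in J_r(f)\setminus E$. Let $g_n$, for infinitely many $n$, be the corresponding branches on $\D_\delta(f^n(x))$, where $\delta\leq\rho_*$. Then $r_n:=\|Df^n(x)\|^{-1}\to0$ along these $n$. Otherwise, by Lemma \ref{lem:koebe}(a), infinitely many iterates would map a fixed neighbourhood of $x$ into discs of radius $\delta$, although it contains a repelling periodic point. For large $n$, the set $g_n(\D_{\delta/2}(f^n(x)))$ lies in $\D_{Cr_n}(x)\setminus E$. By \eqref{eq:conformal} and bounded distortion, its measure is at least $cr_n^t$.

Thus $m$ has positive upper $t$-density at every point of $J_r(f)\setminus E$. By the density theorem \cite[Theorem 6.9]{M}, this set has $\sigma$-finite $t$-dimensional Hausdorff measure.
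\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:limitsets}, Theorem \ref{thm:existence} and Lemma \ref{lem:converse} give
\begin{equation}\label{eq:equal}
 h\leq\dimhyp(f)\leq\dim_HJ_r(f)\leq h.
\end{equation}
The last two of these results now show that the set of exponents is $[h,\infty)$.
\end{proof}

\subsection*{Bowen's formula}
For an open set $U$, define
\[ P_U(t,z):=\limsup_{k\to\infty}\frac1k\log\sum_{w\in U\cap f^{-k}(z)}\|Df^k(w)\|^{-t}. \]

\begin{cor}[Bowen's formula]\label{cor:bowen}
Suppose that $U$ meets $J$ and $\cl U\cap E=\emptyset$. If $0<t<\dimhyp(f)$, then $P_U(t,z)>0$ for all $z\notin E$. For a dense set of points $z\in J$, we have $P_U(t,z)\leq0$ for all $t\geq\dimhyp(f)$. If $f$ has a conformal probability measure of exponent $\dimhyp(f)$, the same holds for $U=X$.
\end{cor}
\begin{proof}
For $t<h$, take a system $\G$ with $\sum\lambda(g)^t>1$, an iterated preimage $z'\in V$ of $z$, and a branch $\psi:D\to U$. The points $\psi\circ g_1\circ\dots\circ g_j(z')$, with $g_i\in\G$, contribute at least $c(\sum\lambda(g)^t)^j$. So $P_U(t,z)>0$.

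Let $m$ be $h$-conformal. By \eqref{eq:conformal}, the $k$-th sum for the exponent $h$ has integral at most $m(U)<\infty$ with respect to $dm(z)$. So it is $O(k^2)$ for $m$-almost every $z$. For $t\geq h$, use $\sum a_i^t\leq(\sum a_i^h)^{t/h}$.
\end{proof}

The restriction to $U$ cannot be dropped in general; see the end of Section \ref{sec:examples}.

\section{Dynamical dimension}\label{sec:entropy}

Let $\mu$ be an ergodic invariant probability measure of positive, possibly infinite, entropy. We work in its natural extension, whose points are the two-sided orbits $(x_i)_{i\in\Z}$.

\begin{lem}[Typical orbits are not shadowed]\label{lem:shadow}
There are $\eps,\eta\in(0,1)$ with the following property. Let $Y_n\subset X$ be sets with $\#Y_n\leq e^{\eta n}$ for large $n$. Then, for almost every orbit and all sufficiently large $n$, no $y\in Y_n$ satisfies
\begin{equation}\label{eq:shadow}
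 \dist(f^i(y),x_{i-n})<\eps\qquad\text{for }0\leq i\leq(1-\eps)n.
\end{equation}
Furthermore, $\mu(J)=1$.
\end{lem}
\begin{proof}
Choose a finite partition $\mathcal Q$ of $X$, whose boundary has measure zero, and $\eta\in(0,1)$ with $h_\mu(f,\mathcal Q)\geq4\eta$. Choose $\gamma\in(0,1)$ so small that, for large $n$, at most $e^{\eta n}$ words in $\mathcal Q^n$ differ from a given word in at most $2\gamma n$ places. Choose $\eps\leq\gamma$ so that the $\eps$-neighbourhood $N$ of the boundary of $\mathcal Q$ has $\mu(N)<\gamma$.

Apply the theorems of Birkhoff and Shannon--McMillan--Breiman to the inverse of the natural extension. For almost every orbit and all large $n$, at most $\gamma n$ of the points $x_{-n},\dots,x_{-1}$ lie in $N$, and their itinerary defines a cylinder of measure at most $e^{-3\eta n}$. If \eqref{eq:shadow} holds, this itinerary differs in at most $2\gamma n$ places from a word determined by $y$. So the orbit lies in one of at most $e^{2\eta n}$ cylinders, each of measure at most $e^{-3\eta n}$. The Borel--Cantelli lemma proves the first claim.

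If $\mu(J)<1$, there is an open set $U$ of positive measure with $\diam f^i(U)<\eps$ for all $i$. Since $x_{-n}\in U$ infinitely often, this contradicts the first claim for $Y_n=\{y\}$, $y\in U$.
\end{proof}

The \emph{singular set} $S(f)$ is the smallest closed subset of $X$ over whose complement $f$ is a covering map.

\begin{thm}[Positive entropy and radial points]\label{thm:radial}
If $S(f)$ is finite, then $\mu(J_r(f))=1$.
\end{thm}
\begin{proof}
Let $\eps$ and $\eta$ be as in Lemma \ref{lem:shadow}. By Lemma \ref{lem:koebe}, there is $\bar\rho\leq\rho_*$ such that every branch on a disc $\D_\rho(z)$, with $z\in J$ and $\rho\leq\bar\rho$, maps $\D_{\rho/2}(z)$ to a set of diameter less than $\eps$.

As $\mu$ has no atoms, almost every orbit lies in $J$ and contains no critical point. Let $g_n$ be the germ of $f^{-n}$ that takes $x_0$ to $x_{-n}$. Let $\rho_n\in(0,\bar\rho]$ be the largest radius for which $g_n$ extends to a branch on $\D_{\rho_n}(x_0)$. The sequence $\rho_n$ is non-increasing. Let $Y_n$ be the union of $S(f)$ and an $e^{-\eta n/3}$-dense subset of $X$ with $O(e^{2\eta n/3})$ elements.

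Every point $y\in g_n(\D_{\rho_n/2}(x_0))$ satisfies \eqref{eq:shadow}, because $f^i(y)$ and $x_{i-n}$ both lie in $g_{n-i}(\D_{\rho_{n-i}/2}(x_0))$. So, almost surely and for large $n$, this domain avoids $Y_n$. By Lemma \ref{lem:koebe}(a),
\[ \rho_n\|Dg_n(x_0)\|\leq Ce^{-\eta n/3}. \]
Let $U_n$ be the disc of radius $(1-n^{-2})\rho_n$ around $x_0$. For large $n$ and $\eps n\leq j\leq n$, Lemma \ref{lem:koebe}(b) now gives
\[ \diam g_j(U_n)\leq Cn^4e^{-\eta j/3}<\eps. \]
Thus every point of $g_n(U_n)$ satisfies \eqref{eq:shadow}, and so $g_n(U_n)$ avoids $S(f)$ for large $n$. Hence $g_{n+1}$ extends to $U_n$, which means that $\rho_{n+1}\geq(1-n^{-2})\rho_n$.

It follows that $\lim\rho_n>0$ almost surely. For some $\delta>0$, the set of orbits with $\lim\rho_n>\delta$ has positive measure. Almost every orbit enters this set infinitely often under the forward shift, and then $x_0\in J_r(f)$.
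\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speiser}]
By Theorem \ref{thm:radial}, the dynamical dimension is at most $\dim_HJ_r(f)$. By Lemma \ref{lem:limitsets} and \eqref{eq:equal}, the numbers (1), (2) and (3) agree.

Let $e\in E$, and take a disc around $e$ that contains no singular value other than $e$. Each component of its preimage either is a logarithmic tract, or has finite degree and contains a preimage of $e$. Since $f$ has infinite degree and $f^{-1}(e)$ is finite, there is a logarithmic tract over $e$. Theorems \ref{thm:main} and \ref{thm:finite} show that (4) equals (2).
\end{proof}

\section{Two counterexamples}\label{sec:examples}

\subsection*{Approximation with control of the dimension}
Fix $t\in(1,2)$. Call a polynomial $p$ of degree at least two \emph{good} if all its critical points escape to $\infty$ and $\dim_H J(p)<t$. For example, $z^2+c$ is good for large $|c|$. Write $\PP(p)$ for the union of the orbits of the finite critical values, and
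\[ \LL^k_p(w):=\sum_{p^k(z)=w}|(p^k)'(z)|^{-t}. \]

If all critical points escape, then $p$ is hyperbolic and $J(p)$ is its filled Julia set. By Bowen's formula for expanding maps \cite{PU}, $p$ is then good if and only if $\sup_{J(p)}\LL_p^k<1$ for some $k$. In this case the same bound holds on a backward invariant neighbourhood of $J(p)$, which contains all high preimages of any bounded set. Hence
\begin{equation}\label{eq:decay}
 \LL^k_p\to0\quad\text{uniformly on compact subsets of }\C\setminus\PP(p).
\end{equation}

Let $K\subset\C$ be a finite union of disjoint closed Jordan domains, and let $\phi$ be holomorphic near $K$. We say that $z\in\C$ \emph{exits} if, for some $j\geq0$, the points $z,\dots,\phi^{j-1}(z)$ lie in $\interior K$ and $\phi^j(z)\notin K$.

\begin{lem}[Gluing]\label{lem:gluing}
Let the components of $K$ be divided into three sets $K^0$, $K'$ and $K''$, of which the last two may be empty. Suppose that $\phi$ agrees on $K^0$ with a good polynomial $p$, that $\phi'\neq0$ on $K''$, and that
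\begin{enumerate}
\item[(a)] all points of $\phi(\partial K\cup K')\cup\PP(p)$ exit;
\item[(b)] $\phi(K)\cap K''=\emptyset$.
\end{enumerate}
Then there are good polynomials $p_i$ such that $p_i\to\phi$ uniformly on $K$, and $|p_i(z)|/(1+|z|)\to\infty$ uniformly outside every neighbourhood of $K$.
\end{lem}
\begin{proof}
Let $Z\subset K$ be the compact set of points that do not exit. By (a), $Z$ has a compact neighbourhood $Y$ disjoint from $\phi(\partial K\cup K')\cup\PP(p)$. Every $z\in K$ with $\phi(z)\in Y$ is a non-critical interior point of $K^0\cup K''$. If $\phi(z)\in Z$, then $z\in Z$.

Define $\LL_\phi^k$ as above, using the orbits in $K$. By (b), a backward orbit of a point of $Z$ cannot be continued once it enters $K''$. So on $Z$ we have $\LL_\phi^k\leq(\sup_Z\LL^1_\phi)\,\LL_p^{k-1}$, and by \eqref{eq:decay},
\begin{equation}\label{eq:model}
 \sup_Z\LL_\phi^k<1\quad\text{for some }k.
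\end{equation}

Let $U_i$ be the $1/i$-neighbourhood of $K$, for large $i$. By Runge's theorem, there are polynomials $q_i$ that converge to $\phi$ uniformly on a neighbourhood of $K$. By Hilbert's lemniscate theorem \cite[Theorem 5.5.8]{Ra}, there are polynomials $\ell_i$ with $|\ell_i|<1$ on $K$ and $|\ell_i|>1$ outside $U_i$. After multiplying by a constant close to $1$, we may assume that $\ell_i'\neq0$ on $\{|\ell_i|=1\}$. Set
\[ p_i:=q_i+\ell_i^M. \]
If $M=M_i$ is large enough, then $p_i\to\phi$ and $p_i'\to\phi'$ uniformly on $K$, and $|p_i(z)|\geq i(1+|z|)$ outside $U_i$.

Suppose that $i$ is large, $z\notin K$ and $p_i(z)\in Y$. Then $z\in U_i$, so $q_i(z)$ is close to $\phi(\partial K)$. Hence $c\leq|\ell_i(z)|^M\leq C$, with positive constants independent of $i$ and $M$. For large $M$, this forces $z$ to be close to $\{|\ell_i|=1\}$, and so
\[ |p_i'(z)|\geq M|\ell_i(z)|^M\,|\ell_i'(z)/\ell_i(z)|-|q_i'(z)|\geq c_iM, \]
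where $c_i>0$ does not depend on $M$. Each value has at most $M\deg\ell_i$ preimages. Since $t>1$, we can choose $M_i$ so that
\begin{equation}\label{eq:small}
 \sum_{z\notin K,\ p_i(z)=w}|p_i'(z)|^{-t}\leq M_i\deg\ell_i\cdot(c_iM_i)^{-t}\leq1/i\qquad\text{for all }w\in Y.
\end{equation}
We also see that, for large $i$, the polynomial $p_i$ has no critical value in $Y$.

Every point that exits has a neighbourhood which escapes under $p_i$ for all large $i$. The same is true of the complement of any neighbourhood of $K$. So the filled Julia sets of the $p_i$ eventually lie in any given neighbourhood of $Z$, in particular in $Y$. Hence all critical points of $p_i$ escape for large $i$.

Finally, suppose that $w_i\in J(p_i)$ converge, along some subsequence, to a point $w$. Then $w\in Z$. The $p_i$-preimages of $w_i$ in $K$ accumulate only at $\phi$-preimages of $w$, and by Hurwitz's theorem there is exactly one near each of these. Together with \eqref{eq:small}, induction on $k$ gives
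\[ \limsup_{i\to\infty}\LL^k_{p_i}(w_i)\leq\LL_\phi^k(w). \]
By \eqref{eq:model}, $p_i$ is good for large $i$.
\end{proof}

Each of our two functions $f$ will be the limit of good polynomials $p_0,p_1,\dots$. Here $p_{n+1}$ is obtained from the lemma with $p=p_n$ and $K^0=\cl B(0,R_n)$, where $R_{n+1}>R_n+1$.

We may take $p_{n+1}$ as close to $p_n$ on $K^0$ as we wish. So, once $p_n$ is chosen, we may prescribe how close $f$ is to be to $p_n$ on $\cl B(0,R_n)$. Thus, at each step, finitely many properties of $p_n$ that are stable under such perturbations can be passed on to $f$.

The radius $R_{n+1}$ is chosen before $p_{n+1}$, with $K\subset B(0,R_{n+1}-1)$. Hence we can make $|p_{n+1}|$ as large as we wish on $\{|z|\geq R_{n+1}\}$, and we use this to make $f$ transcendental. Afterwards we increase $R_{n+1}$ slightly, so that \emph{the circle $|z|=R_{n+1}$ avoids $\PP(p_{n+1})$}.

\begin{obs}[Dimension of the limit]\label{obs:limit}
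Such a limit satisfies $\dimhyp(f)\leq t$.
\end{obs}
\begin{proof}
Otherwise, by \eqref{eq:equal}, $f$ has a system with $\sum\lambda(g)^t>1$. For large $n$, its elements persist near $\cl V$ as branches of an iterate of $p_n$, and satisfy the same inequality. As in Lemma \ref{lem:limitsets}, they generate a subset of $J(p_n)$ of dimension at least $t$. This is impossible, as $p_n$ is good.
\end{proof}

\subsection*{An invariant measure of dimension two}

\begin{proof}[Proof of Theorem \ref{thm:examples}(a)]
\emph{The discs.} Let $\WW_n$ be the set of binary words of length $2^n$, and set
\[ N_n:=\#\WW_n=2^{2^n},\qquad H_n:=2^{n+1}-2,\qquad r_0:=1,\qquad r_{n+1}:=\frac{r_n}{100\sqrt{N_n}}. \]
Note that $H_{n+1}=2H_n+2$ and $r_n^2=2\cdot10^{-4n}/N_n$.

We define discs $\Delta_w=\cl B(a_w,r_n)$ for $w\in\WW_n$, starting from $a_0=10$ and $a_1=20$. For each $u\in\WW_n$, mark $2N_n$ points of $B(a_u,r_n/2)$ with mutual distances at least $10r_{n+1}$. Label them $a_{uv}$ and $b_{vu}$, for $v\in\WW_n$. Thus $a_{uv}\in\Delta_u$ and $b_{uv}\in\Delta_v$.

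\emph{The function.} We maintain the following properties on $\bigcup_{w\in\WW_n}\Delta_w$:
\begin{enumerate}
\item[(i)] $|p_n^j|<R_n$ for $0\leq j<H_n$;
\item[(ii)] $G:=p_n^{H_n}$ is injective, and $R_n<|G|<\min_{|z|=R_n}|p_n(z)|$.
\end{enumerate}
They hold for $R_0=1$ and $p_0=z^2+c$ with $|c|$ large.

Given $p_n$, let $K''=\emptyset$, and let $K'$ be the union of the sets
\[ G\bigl(\cl B(a_{uv},\alpha r_{n+1})\bigr)\quad\text{and}\quad G\bigl(\cl B(b_{uv},\beta r_{n+1})\bigr),\qquad u,v\in\WW_n. \]
Here $2<\alpha<\beta<4$ are chosen so that $\partial K'$ avoids $\PP(p_n)$. Choose $R_{n+1}$ with $K\cup\Delta_0\cup\Delta_1\subset B(0,R_{n+1}-1)$. Choose points $c_{uv}$ with $|c_{uv}|>R_{n+1}+10$ and mutual distances at least $10$. On the two kinds of components of $K'$, define
\[ \phi:=G^{-1}+b_{uv}-a_{uv}\qquad\text{and}\qquad\phi:=G^{-1}+c_{uv}-b_{uv}, \]
respectively.

The image of a component of the second kind lies outside $K$. The image of a component of the first kind spends $H_n$ steps in $\interior K^0$, and then lies in the interior of a component of the second kind. So all points of $\phi(K')$ exit. By (ii), $\phi(\partial K^0)$ is disjoint from $K$. A point of $\PP(p_n)$ stays in $\interior K^0$ until it lands in $\interior K'$ or outside $K$, so it exits too. Hence Lemma \ref{lem:gluing} applies.

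On $\cl B(a_{uv},2r_{n+1})$, the map $\phi^{H_n+1}$ is the translation taking $a_{uv}$ to $b_{uv}$, and $\phi^{H_{n+1}}$ is the translation taking $a_{uv}$ to $c_{uv}$. All intermediate images lie in $\interior K$. So a sufficiently good approximation $p_{n+1}$ satisfies (i) and (ii). Moreover, we can ensure that $\psi_{uv}:=f^{H_n+1}|_{\Delta_{uv}}$ satisfies
\begin{equation}\label{eq:psi}
 |\psi_{uv}'-1|<1/2\qquad\text{and}\qquad\psi_{uv}(\Delta_{uv})\subset B(b_{uv},2r_{n+1})\subset\Delta_v,
\end{equation}
and that, with $\Delta:=\Delta_0\cup\Delta_1$,
\begin{equation}\label{eq:away}
 f^{H_n}(\Delta_w)\cap\Delta=\emptyset\qquad\text{for $w\in\WW_n$ and $n\geq1$}.
\end{equation}

\emph{The measure.} Let $T(x,\omega)=(x+1,\sigma\omega)$ be the product of the $2$-adic odometer and the two-sided $(\frac12,\frac12)$-Bernoulli shift, with its product measure $\Prob$. It is ergodic, since the shift is mixing. For $\xi=(x,\omega)$, let $x_0,x_1,\dots$ be the binary digits of $x$. Let $j_n:=\sum_{i<n}2^ix_i$, and let $w_n\in\WW_n$ be the block of $\omega$ that starts at position $-j_n$. Then $w_n$ is the first half of $w_{n+1}$ if $x_n=0$, and the second half if $x_n=1$.

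Define $\chi_n:\Delta_{w_{n+1}}\to\Delta_{w_n}$ to be the inclusion if $x_n=0$, and $\psi_{w_{n+1}}$ if $x_n=1$. These maps are $2$-bi-Lipschitz by \eqref{eq:psi}, and $2^nr_n\to0$. So there are unique points $\pi_n(\xi)\in\Delta_{w_n}$ with $\pi_n(\xi)=\chi_n(\pi_{n+1}(\xi))$ for all $n$. Set $\pi:=\pi_0$ and $\nu:=\pi_*\Prob$.

Suppose that $x_0=\dots=x_{n-1}=1$ and $x_n=0$, and set $\tau(\xi):=n+1$. Since $\sum_{i<j}(H_i+1)=H_j-j$, we have
\[ f^j(\pi(\xi))=f^{H_j}(\pi_j(\xi))\qquad\text{for }0\leq j\leq n. \]
For $j\geq1$, these points lie outside $\Delta$ by \eqref{eq:away}. The map $T$ changes neither $w_i$ nor $x_i$ for $i>n$, and turns the first digits of $x$ into $0,\dots,0,1$. So $\pi_{n+1}(T\xi)=\pi_{n+1}(\xi)=\pi_n(\xi)$, and
\[ \pi(T\xi)=f^{H_n+1}(\pi_n(\xi))=f^{\tau(\xi)}(\pi(\xi)). \]
Thus $\pi$ semiconjugates $T$ to the first return map of $f$ to $\Delta$. This return map is ergodic for $\nu$. It has entropy at least $\log2$, because $\pi(\xi)\in\Delta_{\omega_0}$. As $\int\tau\,d\Prob=2$,
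\[ \mu:=\frac12\sum_{j\geq0}(f^j\circ\pi)_*\bigl(\Prob|_{\{\tau>j\}}\bigr) \]
is an ergodic $f$-invariant probability measure with $\mu|_\Delta=\nu/2$. Its entropy is positive by Abramov's formula, and $\mu(J(f))=1$ by Lemma \ref{lem:shadow}.

\emph{The dimension.} An \emph{$n$-cylinder} is a set on which $x_0,\dots,x_{n-1}$ and $w_n$ are prescribed. It has probability $2^{-n}/N_n\leq10^{4n}r_n^2$. On an $n$-cylinder, $\pi$ is the composition of $\pi_n$ with a fixed $2^n$-bi-Lipschitz map. The $(n+1)$-cylinders inside it are sent by $\pi_n$ into the $2r_{n+1}$-neighbourhoods of distinct marked points. It follows that the $\pi$-images of distinct $n$-cylinders have distance at least $2^{-n}r_n$.

Let $A$ be a Borel set of Euclidean diameter $d$, where $2^{-n-1}r_{n+1}\leq d<2^{-n}r_n$. Then $\pi^{-1}(A)$ lies in one $n$-cylinder, and its $\pi_n$-image has diameter at most $2^nd$. So it meets at most $C4^nd^2/r_{n+1}^2$ of the $(n+1)$-cylinders, and
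\[ \nu(A)\leq C\,4^n\,10^{4(n+1)}\,d^2. \]
Since $d<r_n\leq\sqrt{2/N_n}$, this gives $\nu(A)\leq C_sd^s$ for every $s<2$. Hence $\dim_H\mu=2$. By Observation \ref{obs:limit}, $f_1:=f$ is as required.
\end{proof}

\subsection*{A function without finite conformal measures}

\begin{proof}[Proof of Theorem \ref{thm:examples}(b)]
We maintain the property that $|p_n|>R_n+1$ on $\{|z|\geq R_n\}$, starting from any good $p_0$ and a large $R_0$ for which the circle avoids $\PP(p_0)$. In step $n$, write $p=p_n$ and $R=R_n$, and set $R_n':=1+\max_{|z|\leq R}|p(z)|$. We will choose a small $\sigma=\sigma_n>0$ and define
\[ J_n:=J(f)\cap B(0,R),\qquad I_n:=\{R\leq|z|\leq R+\sigma\},\qquad A_n:=\{R+\sigma<|z|<R_n'\}. \]
We require $|f|<R_n'$ on $\cl B(0,R_n)$, and we will arrange that $f(A_n)\subset A_{n+1}$ for all $n$. Then the annuli $A_n$ lie in the Fatou set, and therefore
\begin{equation}\label{eq:trap}
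 f(J_n)\subset J_n\cup I_n.
\end{equation}

\emph{Orbits in the disc.} Choose $\sigma'\in(0,1/3)$ so that $\{R\leq|z|\leq R+\sigma'\}$ avoids $\PP(p)$; we will take $\sigma<\sigma'$. Each of the finitely many points of $\PP(p)\cap B(0,R)$ leaves $B(0,R)$ by landing in $\{R+\sigma'<|z|<R_n'\}\subset A_n$. So these points have an open neighbourhood $O\subset B(0,R)$ that lies in the Fatou set of $f$, provided that $f$ is close enough to $p$ on $\cl B(0,R)$. The compact set $Y:=\cl B(0,R+\sigma')\setminus O$ then contains $J_n\cup I_n$ and avoids $\PP(p)$.

For $w\in Y$, let $\Sigma_j(w)$ be the sum of $\|Df^j(z)\|^{-t}$ over all $z\in f^{-j}(w)$ with $z,\dots,f^{j-1}(z)\in B(0,R)$. By \eqref{eq:decay}, there are $k\geq1$ and $C\geq1$ such that, with $p$ in place of $f$,
\begin{equation}\label{eq:sums}
 \Sigma_k<1/2\quad\text{and}\quad\Sigma_1,\dots,\Sigma_k<C\qquad\text{on }Y.
\end{equation}
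The iterated $p$-preimages of $Y$ are non-critical points of $B(0,R)$. So \eqref{eq:sums} is stable, and we impose it on $f$.

\emph{New preimages.} Let $Q_n$ be a closed disc of radius $1$ in $\{|z|>R_n'+1\}$ that avoids $\PP(p)$. Set $L:=\lceil1/\sigma\rceil$ and $\delta:=\sqrt\sigma/10$. For small $\sigma$, there are $2L$ disjoint discs $\cl B(c_l,\delta)$ in the interior of $Q_n$. Let $b_1,\dots,b_L$ be equally spaced on the circle $|z|=R+3\sigma$, and define
\[ g_l(w):=c_l+\frac{\delta\sigma}{w-b_l}\quad(1\leq l\leq L),\qquad g_l(w):=c_l+\frac{\delta w}{R+1}\quad(L<l\leq2L). \]
Each $g_l$ maps $\cl B(0,R+2\sigma)$ into $\cl B(c_l,\delta)$. Let $K''$ be the union of the images, let $\phi:=g_l^{-1}$ on them, and let $K'=\emptyset$.

Every $w\in I_n$ is within distance $O(\sigma)$ of some $b_l$, and then $\|Dg_l(w)\|\geq c\sigma^{-1/2}$. For $l>L$, we have $\|Dg_l\|\geq c\sigma^{1/2}$ on $\cl B(0,R)$. Here $c>0$ does not depend on $\sigma$. Fix numbers $t_n\in[t,2)$ with $t_n\to2$. If $\sigma$ is small enough, then
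\begin{equation}\label{eq:gain}
 \max_l\|Dg_l\|>2kC\ \text{ on }I_n,\qquad\sum_l\|Dg_l\|^s>1\ \text{ on $\cl B(0,R)$ for }0\leq s\leq t_n.
\end{equation}

The set $\phi(\partial K)$ is disjoint from $K$, the set $\phi(K)$ is disjoint from $Q_n$, and all points of $\PP(p)$ exit. So Lemma \ref{lem:gluing} applies. Choose $R_{n+1}$ with $Q_n\subset B(0,R_{n+1}-1)$. As $\cl{A_n}\cap K=\emptyset$, we can choose $p_{n+1}$, and hence $f$, to have modulus greater than $R_{n+1}+2$ on $\cl{A_n}$. This gives $f(A_n)\subset A_{n+1}$. We can also ensure that $f$ has inverse branches on a neighbourhood of $\cl B(0,R+\sigma)$, again called $g_l$, which have disjoint images in $Q_n$ and satisfy \eqref{eq:gain}.

\emph{Conformal measures.} Every point of $\C$ has preimages in $Q_n$ for all large $n$, so $E=\{\infty\}$. Let $m$ be an $s$-conformal measure. We claim that $m(Q_n)\geq m(J_n)$ for all $n$. For $s\leq t$, this follows from \eqref{eq:conformal} and the second part of \eqref{eq:gain}.

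Let $s>t$. By \eqref{eq:trap}, a point of $J_n$ either stays in $J_n$ for $k$ steps or first leaves it by entering $I_n$ at a time $j\leq k$. Using \eqref{eq:sums} and $\sum a_i^s\leq(\sum a_i^t)^{s/t}$, we obtain
\[ m(J_n)\leq\tfrac12m(J_n)+kC^{s/t}m(I_n). \]
As $m(J_n)<\infty$, the first part of \eqref{eq:gain} gives
\[ m(J_n)\leq2kC^{s/t}m(I_n)\leq(2kC)^sm(I_n)\leq m(Q_n). \]
This proves the claim. The discs $Q_n$ are disjoint, and $m(J_n)$ increases to $m(\C)>0$. Hence $m(\C)=\infty$. By Observation \ref{obs:limit}, $f_2:=f$ is as required.
\end{proof}

\begin{remark}
By \eqref{eq:gain}, the sum of $\|Df_2(z)\|^{-s}$ over the preimages $z$ of any point of $\C$ diverges for every $s<2$. So the spherical pressure of \cite{BKZ1} is infinite for all $s<2$, although $\dimhyp(f_2)\leq t$.
\end{remark}

\appendix
\section*{Appendix: Conformal measures and logarithmic tracts}

Let $f$ be a transcendental meromorphic function. For $e\in\Ch$, let $\iota_e$ be a rotation of the sphere that takes $\infty$ to $e$. A \emph{logarithmic tract} over $e$ is a domain $T_e\subset\C$ with a conformal isomorphism $G_e:\{\operatorname{Re}\zeta>x_0\}\to T_e$ such that $f\circ G_e=\iota_e\circ\exp$. The tail estimate below is similar to the one in \cite{BKZ2}.

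\begin{proof}[Proof of Theorem \ref{thm:finite}]
Fix a tract over each $e\in E\cap J$. By increasing $x_0$, we may assume that the tracts avoid $E$. The sets $G_e(\{\operatorname{Re}\zeta\geq x_0+1\})$ are admissible, with $S_K=\{e\}$. We include them in all the sets $K_n$, and consider the measures $m_n$ from the proof of Theorem \ref{thm:existence}.

For large integers $x$, set
\begin{align*}
 Y_x&:=\Ch\setminus\bigcup_{e\in E}\iota_e\bigl(\{w\in\Ch:|w|\geq\exp x\}\bigr),\\
 \Omega_x&:=\bigcup_{e\in E\cap J}G_e\bigl([x,x+1)\times[0,2\pi)\bigr).
\end{align*}
Then $J\cap(Y_{x+1}\setminus Y_x)\subset f(\Omega_x)$. On the rectangle $[x,x+1)\times[0,2\pi)$, Koebe's theorems give $|G_e|\leq Cx^2$ and $|G_e'|\geq x^{-3}/C$. They also show that the image of the rectangle has Euclidean distance at least $x^{-3}/C$ from $\partial T_e$. Hence, for large $x$,
\[ \Omega_x\subset Y_x\qquad\text{and}\qquad\|Df\|\leq Cx^7\exp(-x)\ \text{ on }\Omega_x. \]
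By \eqref{eq:forward}, there is $x_1$, independent of $n$, such that
\[ m_n(Y_{x+1}\setminus Y_x)\leq\exp(-tx/2)\,m_n(Y_x)\qquad\text{for }x\geq x_1. \]

We already know that $m_n(Y_{x_1})$ is bounded for large $n$, and that $m_n(E)=0$. So the total masses are bounded for large $n$, and $m_n(\Ch\setminus Y_x)\to0$ uniformly as $x\to\infty$. Therefore the limit $m$ is finite, and the convergence is weak convergence on $\Ch$, with $m(E)=0$. Now \eqref{eq:limit} holds for all continuous $\varphi\geq 0$ with compact support in $\C$. As before, it follows that \eqref{eq:conformal} holds for all Borel sets $A\subset\C$ on which $f$ is injective. Normalising $m$ completes the proof.
\end{proof}

\end{document}
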